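\documentclass[11pt, letterpaper]{amsart}
\usepackage{fullpage,amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title{Commutative association schemes with noncyclotomic eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{splitting field} of a commutative association scheme is the field generated by the eigenvalues of its adjacency matrices. A question of Norton, recorded by Bannai and Ito, asks whether this field is always contained in a cyclotomic field. We answer the question negatively, using a construction that resembles Andrews' version of the method of little groups. The counterexamples include a symmetric scheme on $165$ points and a vertex-transitive symmetric scheme with seven classes whose splitting field has Galois group $S_3$. We also construct, for every $n$, a symmetric scheme with an eigenvalue of degree $n$ over the union of all cyclotomic fields.
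\end{abstract}
\maketitle

\section{Introduction}

Commutative association schemes provide a setting for character theory in which no group is required. A scheme is a partition of the ordered pairs from a finite set into relations whose adjacency matrices span a commutative algebra, and the eigenvalues of these matrices take the place of character values. The character values of a finite group are sums of roots of unity, so it is natural to ask whether the eigenvalues of a commutative scheme always lie in a cyclotomic field. This is the \emph{cyclotomic eigenvalue question}. It is attributed to Norton, who raised it in 1980, and it appears in the book of Bannai--Ito \cite{BI}; see \cite{HM} for its history.

\bigbreak

The answer is known to be positive in several cases. If the relations are the orbitals of a permutation group, the eigenvalues are rational combinations of character values of that group. If there are at most two classes, the eigenvalues are at worst quadratic. In \cite{Mu}, Munemasa gives a positive answer for all schemes with rational Krein parameters. In the other direction, Herman--Maleki \cite{HM} find feasible parameter sets of rank five with noncyclotomic eigenvalues, but do not construct schemes with these parameters. To our knowledge no counterexample has been given before.

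\bigbreak

Our construction has a parallel in the paper \cite{An}, in which Andrews builds supercharacter theories of a semidirect product $N \rtimes H$ with $N$ abelian. The method of little groups sorts the characters of $N \rtimes H$ according to the linear characters $\psi$ of $N$. Andrews attaches to each $\psi$ a smaller structure of his choosing in place of the full character theory of the stabilizer. These choices fit together into an algebra closed under two products, provided that those made for $\psi$ and $\varphi$ are compatible with the one made for $\psi\varphi$. We work similarly with matrices, attaching to each character of an abelian group a commutative matrix algebra. The algebras we use are weighted adjacency algebras in the sense of Higman \cite{Hi}. Splitting an abelian cover by characters is familiar from the work of Godsil--Hensel \cite{GH} and Iverson--Mixon \cite{IM}, and the way in which our schemes join several parts is modeled on Cameron's linked symmetric designs \cite{Ca}.

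\bigbreak

We show that the cyclotomic eigenvalue question has a negative answer, even for symmetric schemes. For all primes $\ell \geq 5$ and $p \equiv 1 \pmod{\ell}$ there is a counterexample on $3\ell p$ points (Theorem~\ref{thmthree}); the smallest of these has $165$ points. There is also a symmetric scheme with seven classes, invariant under a regular group of order $609$, whose splitting field is that of
\[
        T^3-87T+58,
\]
a polynomial with Galois group $S_3$ (Theorem~\ref{thmseven} and Example~\ref{ex609}). Finally, for each $n \geq 2$ there is a symmetric scheme with an eigenvalue of degree $n$ over the union of all cyclotomic fields (Theorem~\ref{thmdegree}).

\bigbreak

The mechanism is easiest to see in the first family. The points are divided into three parts, and consecutive parts are joined using three multiplicative characters of $\F_p$ whose product is trivial. When the characters are not all equal, rotating the parts does not preserve the relations. It does preserve the intersection numbers, because a Jacobi sum is a symmetric function of the three characters. A full circuit of the parts acts as a product of three Gauss sums, and the cube roots of this product are eigenvalues.

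\bigbreak

Sections~\ref{secschemes} and~\ref{secgauss} collect what we need about association schemes and Gauss sums. The general construction is given in Section~\ref{seccovers}, and Section~\ref{secthree} applies it to answer the question. We pass to a coarser, vertex-transitive scheme in Section~\ref{seccoarser}, and obtain eigenvalues of arbitrary degree in Section~\ref{secdegree}.

\section{Association schemes}\label{secschemes}

If $\Omega$ is a finite set, we write $M_\Omega(\C)$ for the complex matrices with rows and columns indexed by $\Omega$, and $I$ and $J$ for the identity and all-ones matrices. The \emph{adjacency matrix} $A(R)$ of a relation $R \subseteq \Omega \times \Omega$ is its indicator function, viewed as a matrix.

\begin{definition}
A partition of $\Omega \times \Omega$ into nonempty relations is a \emph{commutative association scheme} if
\begin{enumerate}
\item[(AS1)] the diagonal is one of the relations,
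\item[(AS2)] the transpose of each relation is a relation, and
\item[(AS3)] the adjacency matrices span a commutative subalgebra of $M_\Omega(\C)$.
\end{enumerate}
This subalgebra is the \emph{Bose--Mesner algebra}. The relations other than the diagonal are the \emph{classes}, and the scheme is \emph{symmetric} if each of them equals its transpose. The \emph{eigenvalues} of the scheme are those of its adjacency matrices, and the field that they generate is the \emph{splitting field}.
\end{definition}

Besides the matrix product, $M_\Omega(\C)$ carries the entrywise product $\circ$. The following standard characterization plays the role that \cite[Lemma~2.1]{An} plays for supercharacter theories.

\begin{lem}\label{lemtwoproducts}
Let $\A \subseteq M_\Omega(\C)$ be a subspace that contains $I$ and $J$, is closed under $\circ$ and under conjugate transposition, and is a commutative algebra under the matrix product. Then $\A$ is the Bose--Mesner algebra of a commutative association scheme.
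\end{lem}

\begin{proof}
Under $\circ$, the space $\A$ is a unital algebra of functions on $\Omega \times \Omega$, so it is spanned by the indicator functions of the blocks of a partition. Conjugate transposition permutes these indicator functions, which gives (AS2). Since $I \in \A$, the diagonal is a union of blocks. If $D$ is the adjacency matrix of one of them, then $DJ=JD$, and this forces $D=I$.
\end{proof}

There are two ways of coarsening a scheme that we will use.

\begin{lem}\label{lemfusion}
Let $\A$ be the Bose--Mesner algebra of a commutative association scheme on $\Omega$.
\begin{enumerate}
\item Merging each relation with its transpose gives a symmetric association scheme, called the \emph{symmetrization}.
\item If a permutation $\sigma$ of $\Omega$ permutes the relations, then merging the relations in each $\sigma$-orbit gives a commutative association scheme.
\end{enumerate}
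\end{lem}

\begin{proof}
Apply Lemma~\ref{lemtwoproducts} to the symmetric matrices in $\A$ and to the $\sigma$-invariant matrices in $\A$. In the first case, note that a product of commuting symmetric matrices is symmetric.
\end{proof}

Let $\zeta_m = e^{2\pi \sqrt{-1}/m}$, and let $\Qab$ be the union of the fields $\Q(\zeta_m)$. Every subfield of $\Qab$ is Galois over $\Q$, and $\Qab$ contains the square roots of all rational numbers. The cyclotomic eigenvalue question asks whether the eigenvalues of every commutative association scheme lie in $\Qab$.

\section{Gauss sums}\label{secgauss}

Fix a prime $\ell \geq 5$ and a prime $p \equiv 1 \pmod{\ell}$. Let $C = \Z/\ell\Z$ and $K = \Q(\zeta_\ell)$, and recall that $p$ splits completely in $K$. Choose a surjective homomorphism
\[
        \log : \F_p^\times \to C.
\]
As $\ell$ is odd, $\log(-1)=0$. For $x \in \F_p$ let $\theta(x) = \zeta_p^x$. Given a nontrivial character $\psi \in \Irr(C)$ and nonzero $a,b \in C$, define the Gauss sum and the Jacobi sum
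\[
        g_\psi(a) = \sum_{x \neq 0} \psi(a\log x)\theta(x)
        \quad\text{and}\quad
        \tau_\psi(a,b) = \sum_{x \neq 0,1} \psi(a\log x + b\log(1-x)).
\]
Note that $\tau_\psi(a,b) \in \Z[\zeta_\ell]$. Parts (1)--(3) of the next lemma can be found in \cite[Chapter~8]{IR}. Part (4) is Stickelberger's factorization \cite[Chapter~14]{IR}, and is needed only in Section~\ref{secdegree}. We write $\{x\}$ for the fractional part of $x$.

\begin{lem}\label{lemgauss}
Let $\psi$ be nontrivial and let $a,b \in C$ be nonzero.
\begin{enumerate}
\item For $t \in \F_p$, the sum $\sum_{x \neq 0}\psi(a\log x)\theta(tx)$ is equal to $0$ if $t=0$, and to $\psi(-a\log t)g_\psi(a)$ otherwise.
\item We have $g_\psi(-a) = \overline{g_\psi(a)}$ and $g_\psi(a)g_\psi(-a) = p$.
\item If $a+b \neq 0$, then $g_\psi(a)g_\psi(b) = \tau_\psi(a,b)g_\psi(a+b)$. In particular $\tau_\psi(a,b)\overline{\tau_\psi(a,b)}=p$.
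\item The primes of $K$ above $p$ can be labeled $\mathfrak{p}_1,\dots,\mathfrak{p}_{\ell-1}$, in a way depending on $\psi$, so that whenever $a+b \neq 0$ the valuation of $\tau_\psi(a,b)$ at $\mathfrak{p}_m$ is
\[
        \{am/\ell\}+\{bm/\ell\}-\{(a+b)m/\ell\}.
\]
\end{enumerate}
\end{lem}

The remaining two lemmas of this section will be used to show that certain radicals, and their real parts, are not cyclotomic.

\begin{lem}\label{lemradical}
Suppose that $u \in K^\times$ has valuation $\pm1$ at one prime above $p$ and valuation $0$ at another. If $p \nmid n$, then $T^n-u$ is irreducible over $\Qab$.
\end{lem}

\begin{proof}
Since $\Qab$ contains all roots of unity, by Kummer theory it is enough to show that $u$ is not an $m$th power in $\Qab$ for any prime $m$ dividing $n$. Suppose that $u=y^m$ with $y \in \Qab$. Then $K(y)$ is Galois over $\Q$, so all of its primes above $p$ have the same ramification index $e$. Above the prime where $u$ has valuation $\pm 1$, we see that $m$ divides $e$. Modulo the prime where $u$ has valuation $0$, the polynomial $T^m-u$ is separable, so that prime is unramified in $K(y)$. As $p$ is unramified in $K$, this gives $e=1$, a contradiction.
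\end{proof}

\begin{lem}\label{lemrealpart}
Let $\lambda \in \C$ be such that $\lambda^k \in \Qab$ for some $k \geq 1$ and $\lambda\overline{\lambda} \in \Q$. If $\lambda \notin \Qab$, then $\Qab(\lambda+\overline{\lambda}) = \Qab(\lambda)$.
\end{lem}

\begin{proof}
The extension $\Qab(\lambda)/\Qab$ is Galois and contains $\overline{\lambda}$. A nontrivial automorphism sends $\lambda$ to $\zeta\lambda$ for a root of unity $\zeta \neq 1$, and therefore sends $\overline{\lambda}$ to $\zeta^{-1}\overline{\lambda}$. If it fixed $\lambda+\overline{\lambda}$, we would have $\zeta\lambda = \overline{\lambda}$. Then $\lambda^2 = \zeta^{-1}\lambda\overline{\lambda}$ would be a root of unity times a rational number, and $\lambda$ would lie in $\Qab$.
\end{proof}

\section{Association schemes on abelian covers}\label{seccovers}

We first give a general method for assembling a Bose--Mesner algebra from pieces indexed by characters, and then construct suitable pieces from Gauss sums.

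\subsection{Schemes constructed one character at a time}

In this subsection $C$ may be any finite abelian group. Let $B$ be a finite set, and suppose that for each $\psi \in \Irr(C)$ we have chosen a subspace $\A_\psi \subseteq M_B(\C)$ so that the following hold.
\begin{enumerate}
\item[(A1)] Each $\A_\psi$ is a commutative algebra under the matrix product, contains $I$, and is closed under conjugate transposition.
\item[(A2)] If $1$ denotes the trivial character, then $J \in \A_1$.
\item[(A3)] For all $\psi,\varphi \in \Irr(C)$, we have $\A_\psi \circ \A_\varphi \subseteq \A_{\psi\varphi}$.
\end{enumerate}
Define $E_\psi \in M_C(\C)$ by $E_\psi(a,b) = \psi(a-b)/|C|$.

\begin{thm}\label{thmglue}
The space
\[
        \A = \bigoplus_{\psi \in \Irr(C)} \A_\psi \otimes E_\psi
\]
is the Bose--Mesner algebra of a commutative association scheme on $B \times C$. The eigenvalues of an element $\sum_\psi M_\psi \otimes E_\psi$ of $\A$ are the eigenvalues of the matrices $M_\psi$.
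\end{thm}

\begin{proof}
The $E_\psi$ are pairwise orthogonal Hermitian idempotents of rank one, and their sum is $I$. This gives the claim about eigenvalues. Together with (A1), it also shows that $\A$ is a commutative algebra that contains $I$ and is closed under conjugate transposition. As $E_1 = J/|C|$, condition (A2) gives $J \in \A$. Lastly,
\[
        (M \otimes E_\psi)\circ(M' \otimes E_\varphi) = \frac{1}{|C|}(M \circ M')\otimes E_{\psi\varphi},
\]
so $\A$ is closed under $\circ$ by (A3). Lemma~\ref{lemtwoproducts} now applies.
\end{proof}

\begin{remark}
Conditions (A2) and (A3) are the counterparts of (H3) and (H4) in \cite[Section~4]{An}. In that paper the piece attached to $\psi$ is spanned by characters of a group, so all of the values that occur are cyclotomic. Here the entries of the matrices that we use will be roots of unity or zero, but this places no such restriction on their eigenvalues.
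\end{remark}

\subsection{Schemes constructed from Gauss sums}

We return to the notation of Section~\ref{secgauss}. Let $k \geq 3$ and $r \geq 1$, and let $V = \F_p^r$. Write $\wt(z)$ for the number of nonzero coordinates of $z \in V$, and $V^\circ$ for the set of vectors of weight $r$. Suppose that we are given injective functions
\[
        f_1,\dots,f_r : \Z/k\Z \to C.
\]
For $i \in \Z/k\Z$ and $z \in V^\circ$, define
\[
        h_i(z) = \sum_{s=1}^r f_s(i)\log z_s.
\]
Let $B = \Z/k\Z \times V$ and $\Omega = B \times C$; we refer to the sets $\{i\}\times V \times C$ as the \emph{parts} of $\Omega$. We partition $\Omega \times \Omega$ as follows. Given a pair $((i,x,a),(j,y,b))$, put $d=j-i$, $z=y-x$, and $w=\wt(z)$. The pair belongs to
\begin{enumerate}
\item the relation $P_{w,c}$, where $c=b-a$, if $d=0$;
\item the relation $Q_{d,w}$, if $d \neq 0$ and $w<r$; and
\item the relation $R_{d,c}$, where $c = b-a-h_j(z)+h_i(z)$, if $d \neq 0$ and $w=r$.
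\end{enumerate}
Call this partition $\mathcal{X}(f_1,\dots,f_r)$. Since $h_i(-z)=h_i(z)$, the transposes of these relations are $P_{w,-c}$, $Q_{-d,w}$, and $R_{-d,-c}$.

\bigbreak

For nontrivial $\psi$ and $i \neq j$, let
\[
        \gamma_\psi(i,j) = \prod_{s=1}^r g_\psi(f_s(j)-f_s(i)).
\]
By Lemma~\ref{lemgauss}, $\gamma_\psi(j,i) = \overline{\gamma_\psi(i,j)}$ and $\gamma_\psi(i,j)\gamma_\psi(j,i)=p^r$. For distinct $i,i',i''$, set
\[
        \beta_\psi(i,i',i'') = \gamma_\psi(i,i')\gamma_\psi(i',i'')\gamma_\psi(i'',i),
        \quad\text{and let}\quad
        \Gamma_\psi = \prod_{i \in \Z/k\Z}\gamma_\psi(i,i+1).
\]

\begin{definition}
The functions $f_1,\dots,f_r$ are \emph{balanced} if
\[
        \beta_\psi(i+1,i'+1,i''+1) = \beta_\psi(i,i',i'')
\]
for all nontrivial $\psi$ and all distinct $i,i',i'' \in \Z/k\Z$.
\end{definition}

We now describe the algebras $\A_\psi$. For $0 \leq w \leq r$, let $D_w \in M_V(\C)$ be the adjacency matrix of the relation $\wt(y-x)=w$. The span $\mathcal{H}$ of the $D_w$ is the Bose--Mesner algebra of the Hamming scheme. For $t \in V$, the function $x \mapsto \theta(t\cdot x)$ is an eigenvector of $D_w$, with an integer eigenvalue that depends only on $w$ and $\wt(t)$. The algebra $\mathcal{H}$ contains
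\[
        \Pi = (I-J/p)^{\otimes r},
\]
which is the orthogonal projection onto the span of these functions for $t \in V^\circ$.

\bigbreak

Let $S$ be the adjacency matrix of the relation $j=i+1$ on $\Z/k\Z$. For $\psi \in \Irr(C)$ and $d \neq 0$, define $N_{\psi,d} \in M_B(\C)$ by
\[
        N_{\psi,d}((i,x),(j,y)) = \begin{cases}
        \psi(h_j(y-x)-h_i(y-x)) & \text{if } j=i+d \text{ and } y-x \in V^\circ,\\
        0 & \text{otherwise.}\end{cases}
\]
Note that $N_{1,d} = S^d \otimes D_r$. Let
\begin{align*}
        \A_1 &= \operatorname{span}\{S^d \otimes D_w \mid d \in \Z/k\Z,\ 0 \leq w \leq r\}, \text{ and}\\
        \A_\psi &= (I \otimes \mathcal{H}) + \operatorname{span}\{N_{\psi,d} \mid d \neq 0\} \quad\text{for } \psi \neq 1.
\end{align*}

The matrices $N_{\psi,d}$ are best understood in a basis of additive characters. Fix a nontrivial $\psi$. For $i \in \Z/k\Z$ and $t \in V^\circ$, let $v_{i,t}$ be the function on $B$ that vanishes outside $\{i\}\times V$ and satisfies
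\[
        v_{i,t}(i,x) = \psi(h_i(t))\theta(t \cdot x).
\]
These functions form a basis of the image of $I \otimes \Pi$.

\begin{lem}\label{lemshift}
For $\psi \neq 1$ and $d \neq 0$, the matrix $N_{\psi,d}$ annihilates the kernel of $I \otimes \Pi$, and
\[
        N_{\psi,d}\,v_{i+d,t} = \gamma_\psi(i,i+d)\,v_{i,t}.
\]
\end{lem}

\begin{proof}
Let $j=i+d$ and $t \in V$, and let $F$ be the function supported on $\{j\}\times V$ with $F(j,y) = \theta(t\cdot y)$. Then $N_{\psi,d}F$ is supported on $\{i\}\times V$, and
\[
        (N_{\psi,d}F)(i,x) = \theta(t\cdot x)\prod_{s=1}^r\ \sum_{z \in \F_p^\times}\psi\big((f_s(j)-f_s(i))\log z\big)\theta(t_sz).
\]
Each $f_s(j)-f_s(i)$ is nonzero, so Lemma~\ref{lemgauss}(1) applies. The product is zero if $t \notin V^\circ$, and is $\gamma_\psi(i,j)\psi(h_i(t)-h_j(t))$ if $t \in V^\circ$. Both claims follow.
\end{proof}

\begin{thm}\label{thmmain}
Suppose that $f_1,\dots,f_r$ are balanced.
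\begin{enumerate}
\item The partition $\mathcal{X}(f_1,\dots,f_r)$ is a commutative association scheme.
\item Each $\Gamma_\psi$ lies in $K$, and the splitting field is generated over $K$ by the roots of the polynomials $T^k-\Gamma_\psi$.
\item If $\lambda^k = \Gamma_\psi$, then $\lambda\overline{\lambda}=p^r$, and $\lambda$ is an eigenvalue of $A(R_{1,0})$. Furthermore, $\lambda+\overline{\lambda}$ is an eigenvalue of $A(R_{1,0}\cup R_{-1,0})$, which is an adjacency matrix of the symmetrization.
\end{enumerate}
\end{thm}

\begin{proof}
We check the hypotheses of Theorem~\ref{thmglue}. Condition (A2) is clear, as is (A1) for the trivial character. Let $\psi$ be nontrivial, and abbreviate $N_{\psi,d}$ to $N_d$. From the definition, the conjugate transpose of $N_d$ is $N_{-d}$. Each $I \otimes D_w$ acts as a scalar on the image of $I \otimes \Pi$ and preserves its kernel. By Lemma~\ref{lemshift}, it therefore commutes with $N_d$, and the product is a multiple of $N_d$. The same lemma shows that
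\[
        N_dN_{-d} = p^r(I \otimes \Pi),
\]
and that if $d$, $e$, and $d+e$ are all nonzero, then
\begin{align*}
        N_dN_e\,v_{i+d+e,t}
        &= \gamma_\psi(i,i+d)\gamma_\psi(i+d,i+d+e)\,v_{i,t}\\
        &= p^{-r}\beta_\psi(i,i+d,i+d+e)\,N_{d+e}\,v_{i+d+e,t}.
\end{align*}
Since the functions are balanced, the scalar in the last line does not depend on $i$. Thus $N_dN_e$ is a nonzero multiple of $N_{d+e}$, and $\A_\psi$ is an algebra. It also follows that
\begin{equation}\label{eqpowers}
        N_d = \kappa_dN_1^d \qquad (1 \leq d \leq k-1)
\end{equation}
for some scalars $\kappa_d$, so the $N_d$ commute with one another. This proves (A1).

\bigbreak

For (A3), observe that for all $\psi,\varphi \in \Irr(C)$ we have
\[
        N_{\psi,d}\circ N_{\varphi,d} = N_{\psi\varphi,d}
        \quad\text{and}\quad
        (S^d \otimes D_w)\circ(S^d \otimes D_w) = S^d \otimes D_w.
\]
Every other entrywise product of two spanning matrices is zero, because their supports are disjoint. (The matrix $S^d \otimes D_r$ with $d \neq 0$ is covered by the first identity.) As $I \otimes D_w$ belongs to every $\A_\psi$, condition (A3) holds.

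\bigbreak

By the orthogonality of characters,
\begin{equation}\label{eqadjacency}
\begin{aligned}
        A(P_{w,c}) &= \sum_{\psi}\psi(c)\,(I \otimes D_w)\otimes E_\psi,\\
        A(Q_{d,w}) &= \ell\,(S^d \otimes D_w)\otimes E_1, \text{ and}\\
        A(R_{d,c}) &= \sum_{\psi}\psi(c)\,N_{\psi,d}\otimes E_\psi.
\end{aligned}
\end{equation}
Fourier inversion in $c$ shows that these matrices span $\bigoplus_\psi \A_\psi \otimes E_\psi$, and (1) follows from Theorem~\ref{thmglue}.

\bigbreak

Let $\psi$ again be nontrivial. For fixed $t \in V^\circ$, the matrix $N_{\psi,1}$ acts on the span of the $v_{i,t}$ as a weighted cyclic shift, with characteristic polynomial $T^k-\Gamma_\psi$. Hence its nonzero eigenvalues are exactly the roots of this polynomial. By \eqref{eqadjacency} and Theorem~\ref{thmglue}, each such root $\lambda$ is an eigenvalue of $A(R_{1,0})$, and $|\lambda|^2=p^r$ since $|\gamma_\psi(i,j)|^2=p^r$. The real matrix $A(R_{1,0})$ commutes with its transpose $A(R_{-1,0})$, so their sum has the eigenvalue $\lambda+\overline{\lambda}$. This proves (3).

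\bigbreak

The matrices $N_{\psi,d}$ have entries in $K$. It follows from \eqref{eqpowers} and from $N_{\psi,1}^k = \Gamma_\psi(I \otimes \Pi)$ that the $\kappa_d$ and $\Gamma_\psi$ lie in $K$. The eigenvalues of $S^d \otimes D_w$ lie in $\Q(\zeta_k)$, and $\zeta_k$ is a ratio of two roots of $T^k-\Gamma_\psi$. By \eqref{eqpowers} and \eqref{eqadjacency}, all eigenvalues of the scheme lie in the field described in (2). Conversely, the splitting field contains the roots of each $T^k-\Gamma_\psi$ by (3), and $\zeta_\ell$ is an eigenvalue of $A(P_{0,1})$.
\end{proof}

\section{Association schemes with three parts}\label{secthree}

When there are only three parts, the balancing condition holds automatically. Let $k=3$ and $r=1$, let $f:\Z/3\Z \to C$ be any injective function, and put
\[
        e_i = f(i+1)-f(i).
\]
Then $e_0$, $e_1$, and $e_2$ are nonzero and sum to zero. The relation $R_{1,c}$ consists of the pairs $((i,x,a),(i+1,y,b))$ with $x \neq y$ and
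\[
        b-a = c+e_i\log(y-x).
\]

\begin{thm}\label{thmthree}
Let $\ell \geq 5$ and $p \equiv 1 \pmod{\ell}$ be primes. Then $\mathcal{X}(f)$ is a commutative association scheme on $3\ell p$ points, and its symmetrization has $2\ell+1$ classes. Neither scheme has its splitting field contained in a cyclotomic field.
\end{thm}

\begin{proof}
Adding $1$ to each of three distinct elements of $\Z/3\Z$ permutes them cyclically, which does not change $\beta_\psi$. Thus $f$ is balanced and Theorem~\ref{thmmain} applies. In the symmetrization the relations $P_{w,c}$ merge into $\ell+1$ relations, the $Q_{d,0}$ into one, and the $R_{d,c}$ into $\ell$. One of these is the diagonal, which leaves $2\ell+1$ classes.

\bigbreak

Let $\psi$ be nontrivial. By Lemma~\ref{lemgauss},
\begin{equation}\label{eqgamma}
        \Gamma_\psi = g_\psi(e_0)g_\psi(e_1)g_\psi(e_2) = \tau_\psi(e_0,e_1)g_\psi(-e_2)g_\psi(e_2) = p\,\tau_\psi(e_0,e_1).
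\end{equation}
Let $\mathfrak{p}$ be a prime of $K$ above $p$. The Jacobi sum $\tau_\psi(e_0,e_1)$ is an algebraic integer that divides $p$, and $p$ has valuation $1$ at $\mathfrak{p}$. Hence $\Gamma_\psi$ has valuation $1$ or $2$ at $\mathfrak{p}$, and is not a cube in $K$. If $\lambda$ is a cube root of $\Gamma_\psi$, then $[K(\lambda):K]=3$.

\bigbreak

Suppose that $\lambda \in \Qab$. Then $K(\lambda)$ is Galois over $K$, so it contains all three roots of $T^3-\Gamma_\psi$, and therefore contains $\zeta_3$. This is impossible, since $[K(\zeta_3):K]=2$ does not divide $3$. Thus $\lambda \notin \Qab$, and $\lambda+\overline{\lambda} \notin \Qab$ by Lemma~\ref{lemrealpart}. By Theorem~\ref{thmmain}(3), these numbers are eigenvalues of $\mathcal{X}(f)$ and of its symmetrization, respectively.
\end{proof}

\begin{remark}
The crucial intersection numbers can be seen without characters. Let $(\alpha,\alpha'') \in R_{-1,c''}$, and count the points $\alpha'$ with $(\alpha,\alpha') \in R_{1,c}$ and $(\alpha',\alpha'') \in R_{1,c'}$. Taking as coordinates the three sides of the resulting triangle in $\F_p$, we find that they correspond to the projective points $(z_0:z_1:z_2)$ over $\F_p$ with
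\[
        z_0z_1z_2 \neq 0,\qquad z_0+z_1+z_2=0,\qquad\text{and}\qquad \sum_{i}e_i\log z_i = c''-c-c'.
\]
This description does not depend on the part that contains $\alpha$.
\end{remark}

Since $\lambda\overline{\lambda}=p$, equation \eqref{eqgamma} shows that $\lambda+\overline{\lambda}$ is a root of
\begin{equation}\label{eqcubic}
        T^3-3pT-p\big(\tau_\psi(e_0,e_1)+\overline{\tau_\psi(e_0,e_1)}\big).
\end{equation}

\begin{example}
Let $\ell=5$, $p=11$, $\log 2=1$, and $(e_0,e_1,e_2) = (1,1,3)$. As $x$ runs over $\F_{11}\setminus\{0,1\}$, the expression $\log x+\log(1-x)$ takes the values $0,1,2,3,4$ with multiplicities $2,4,0,1,2$. If $\psi(1)=\zeta_5$, then
\[
        \tau_\psi(1,1) = 2+4\zeta_5+\zeta_5^3+2\zeta_5^4.
\]
The symmetrization is a scheme with $11$ classes on $165$ points. The graph $R_{1,0}\cup R_{-1,0}$ has valency $20$, and its eigenvalues include the roots of
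\[
        T^3-33T-\frac{11(1\pm5\sqrt{5})}{2}.
\]
\end{example}

\section{Coarser schemes with a regular automorphism group}\label{seccoarser}

An association scheme whose relations are preserved by a regular permutation group $G$ is the same thing as a Schur ring over $G$. The supercharacter theories of $G$ correspond to the Schur rings that lie in the center of the group algebra (see \cite{He}), and these have cyclotomic eigenvalues. We now show that this fails for Schur rings that are merely commutative.

\bigbreak

Let $\ell=7$, $k=3$, $r=1$, and $f(i)=2^i$, so that $(e_0,e_1,e_2) = (1,2,4)$. Define a permutation of $\Omega$ by
\[
        \sigma(i,x,a) = (i+1,x,2a).
\]
As $h_{i+1}=2h_i$, this permutation sends $P_{w,c}$ to $P_{w,2c}$, fixes $Q_{d,0}$, and sends $R_{d,c}$ to $R_{d,2c}$. Let $\mathcal{Y}_p$ be the scheme obtained from $\mathcal{X}(f)$ by merging the $\sigma$-orbits and then symmetrizing, as in Lemma~\ref{lemfusion}.

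\bigbreak

By \eqref{eqgamma}, we have $p\,\tau_\psi(1,2) = g_\psi(1)g_\psi(2)g_\psi(4)$, and the right side is unchanged when $\psi$ is replaced by $\psi^2$. Thus $\tau_\psi(1,2)$ is fixed by the automorphism $\zeta_7 \mapsto \zeta_7^2$ of $K$, and so lies in $\Q(\sqrt{-7})$. As $\psi$ varies it takes only two values, which are complex conjugates. Let $a_p \in \Z$ be their sum.

\begin{thm}\label{thmseven}
For every prime $p \equiv 1 \pmod 7$, the symmetric scheme $\mathcal{Y}_p$ has seven classes, and its relations are preserved by a regular group isomorphic to $\Z/p\Z \times (\Z/7\Z \rtimes \Z/3\Z)$. Its splitting field is the splitting field of
\[
        T^3-3pT-pa_p,
\]
and has Galois group $S_3$ over $\Q$.
\end{thm}

\begin{proof}
The orbits of multiplication by $2$ on $C$ are $\{0\}$, $\{1,2,4\}$, and $\{3,5,6\}$, and negation exchanges the last two. The relations $P_{w,c}$ therefore merge into four relations of $\mathcal{Y}_p$, the $Q_{d,0}$ into one, and the $R_{d,c}$ into three. This gives seven classes. Each is preserved by $\sigma$ and by the translations in the second and third coordinates, and these permutations generate a regular group of the stated form.

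\bigbreak

The relation $R_{1,0}\cup R_{-1,0}$ belongs to $\mathcal{Y}_p$. By Theorem~\ref{thmmain}(3) and \eqref{eqcubic}, the three roots of the cubic are among its eigenvalues. They are not in $\Qab$, by the proof of Theorem~\ref{thmthree}. By the Kronecker--Weber theorem, the splitting field $F$ of the cubic is not abelian over $\Q$. So $F$ has Galois group $S_3$, and it is contained in the splitting field of $\mathcal{Y}_p$.

\bigbreak

For the reverse containment, let $\lambda$ be a cube root of one of the $\Gamma_\psi$, and let $L = \Q(\sqrt{-7},\zeta_3,\lambda)$. This field has degree at most $12$. It contains $\overline{\lambda}=p/\lambda$, so it is stable under complex conjugation and contains the cube roots of every $\Gamma_\psi$. The sum of $\psi(c)$ over an orbit of multiplication by $2$ lies in $\Q(\sqrt{-7})$, and $N_{\psi,-1}$ is the conjugate transpose of $N_{\psi,1}$. It follows from \eqref{eqadjacency} that the eigenvalues of $\mathcal{Y}_p$ lie in $L$. They are real, and $L \cap \mathbb{R}$ has degree at most $6$, so the splitting field is $F$.
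\end{proof}

\begin{example}\label{ex609}
Let $p=29$ and $\log 2=1$. As $x$ runs over $\F_{29}\setminus\{0,1\}$, the expression $\log x+2\log(1-x)$ takes the value $0$ three times, each of $1,2,4$ six times, and each of $3,5,6$ twice. Hence
\[
        \tau_\psi(1,2) = -1\pm2\sqrt{-7}
\]
and $a_{29}=-2$. The scheme $\mathcal{Y}_{29}$ has $609$ points, and its splitting field is that of $T^3-87T+58$. This polynomial is Eisenstein at $29$, and its discriminant is $2^4\cdot3^3\cdot7\cdot29^2$.
\end{example}

\section{Eigenvalues of arbitrary degree}\label{secdegree}

For $k>3$ the balancing condition is a real restriction. We meet it by using many coordinates, arranged in groups of four so that each group affects only one pair of parts.

\bigbreak

Let $k \geq 4$ and $\ell \geq k+2$, and identify $\Z/k\Z$ with $\{0,1,\dots,k-1\}$. For nontrivial $\psi$, define
\[
        u_\psi = \frac{g_\psi(1)g_\psi(3)}{g_\psi(2)^2} = \frac{\tau_\psi(1,3)}{\tau_\psi(2,2)}.
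\]
This is an element of $K$ with $\overline{u_\psi} = u_\psi^{-1}$.

\begin{lem}\label{lemtournament}
Let $r=2k(k-1)$. There are injective functions $f_1,\dots,f_r:\Z/k\Z \to C$ such that, for all nontrivial $\psi$,
\[
        \gamma_\psi(i,j) = \begin{cases} p^{r/2}u_\psi & \text{if } i<j,\\ p^{r/2}u_\psi^{-1} & \text{if } i>j.\end{cases}
\]
These functions are balanced, and $\Gamma_\psi = p^{rk/2}u_\psi^{k-2}$.
\end{lem}

\begin{proof}
For each pair $i_0<i_1$ we define four of the functions. Fix a bijection from the other $k-2$ elements of $\Z/k\Z$ to $\{3,\dots,k\}$. For $a \in \{0,-1\}$ and $b \in \{1,2\}$, extend it to a function $f^{a,b}$ by setting $f^{a,b}(i_0)=a$ and $f^{a,b}(i_1)=b$. The integers $-1,0,\dots,k$ are distinct modulo $\ell$, so each $f^{a,b}$ is injective as a function to $C$. The four functions attached to the pair are
\[
        f^{0,1},\qquad f^{-1,2},\qquad -f^{0,2},\qquad\text{and}\qquad -f^{-1,1}.
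\]
Given $i \neq j$, write $\delta^{a,b} = f^{a,b}(j)-f^{a,b}(i)$. These four functions contribute the factor
\[
        g_\psi(\delta^{0,1})\,g_\psi(\delta^{-1,2})\,g_\psi(-\delta^{0,2})\,g_\psi(-\delta^{-1,1})
\]
to $\gamma_\psi(i,j)$. If $i_0 \notin \{i,j\}$, then $\delta^{a,b}$ does not depend on $a$; if $i_1 \notin \{i,j\}$, then it does not depend on $b$. In either case the factor is $p^2$, by Lemma~\ref{lemgauss}(2). If $(i,j) = (i_0,i_1)$, the factor is
\[
        g_\psi(1)g_\psi(3)g_\psi(-2)^2 = p^2u_\psi,
\]
and if $(i,j) = (i_1,i_0)$ it is the complex conjugate $p^2u_\psi^{-1}$. Multiplying over all pairs $i_0<i_1$ gives the formula for $\gamma_\psi(i,j)$.

\bigbreak

It follows that $\beta_\psi(i,i',i'')$ is $p^{3r/2}u_\psi$ when $(i,i',i'')$ is a cyclic permutation of an increasing triple, and is $p^{3r/2}u_\psi^{-1}$ otherwise. Adding $1$ modulo $k$ preserves cyclic order, so the functions are balanced. Finally, in the product defining $\Gamma_\psi$ the exponent of $u_\psi$ is $-1$ for $i=k-1$, and is $1$ for each of the other $k-1$ values of $i$.
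\end{proof}

\begin{thm}\label{thmdegree}
For every $n \geq 2$, there is a symmetric association scheme with an eigenvalue that generates a cyclic extension of $\Qab$ of degree $n$.
\end{thm}

\begin{proof}
Let $k=2n$. Choose a prime $\ell \geq k+2$ and, by Dirichlet's theorem, a prime $p \equiv 1 \pmod \ell$. Let $f_1,\dots,f_r$ be as in Lemma~\ref{lemtournament}, and fix a nontrivial $\psi$. By Lemma~\ref{lemgauss}(4), the valuation of $u_\psi$ at $\mathfrak{p}_m$ is
\[
        \{m/\ell\}+\{3m/\ell\}-2\{2m/\ell\}.
\]
This is $0$ for $m=1$ and $-1$ for $m=(\ell-1)/2$. As $p>n$, Lemma~\ref{lemradical} shows that an $n$th root $y$ of $u_\psi$ has degree $n$ over $\Qab$. The extension $\Qab(y)/\Qab$ is cyclic by Kummer theory.

\bigbreak

Let $\lambda = p^{r/2}u_\psi/y$. Then $\lambda^k = p^{rk/2}u_\psi^{k-2} = \Gamma_\psi$. By Theorem~\ref{thmmain}, the number $\lambda+\overline{\lambda}$ is an eigenvalue of the symmetrization of $\mathcal{X}(f_1,\dots,f_r)$, and by Lemma~\ref{lemrealpart},
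\[
        \Qab(\lambda+\overline{\lambda}) = \Qab(\lambda) = \Qab(y). \qedhere
\]
\end{proof}

\section{Further directions}

All of the schemes in this paper are imprimitive, since the parts form a system of imprimitivity. Our construction says nothing about the cyclotomic eigenvalue question for primitive schemes, or for the schemes of distance-regular graphs. We also do not know the least number of classes in a counterexample. It is at least three, and Theorem~\ref{thmseven} shows that it is at most seven; the parameter sets of \cite{HM} are natural candidates for narrowing this range.

\bigbreak

By Theorem~\ref{thmmain}(2), the splitting fields obtained here are Kummer extensions of cyclotomic fields, so their Galois groups are metabelian. It would be interesting to know whether the Galois group of the splitting field of a commutative scheme can fail to be solvable. Theorem~\ref{thmglue} does not appear to rule this out, but an example would require algebras $\A_\psi$ that are not built from weighted cyclic shifts.

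\end{document}
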